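\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Cp}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gld}{gl.dim}

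\begin{document}
\title[Twisted character varieties and crepant resolutions]{Twisted character varieties as deformations of noncommutative crepant resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the smooth twisted $\GL_n$ character variety of a closed surface of genus at least two is a deformation of a twisted noncommutative crepant resolution of the singular untwisted character variety. Both are fibres of one flat family of homologically smooth algebras, which also contains resolutions of the character varieties of every other degree. The family is the quantum group deformation of the twisted character variety, and the main step is to show that its generic fibre has finite homological dimension.
\end{abstract}
\maketitle

\section{Introduction}

The spaces studied in this paper are the \textit{character varieties} of a closed surface of genus\footnote{We always take $g\geq 2$ and $n\geq 2$.} $g$,
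\[
\M_z:=\Big\{A_1,B_1,\ldots,A_g,B_g\in\GL_n(\Cp)\ \Big|\ \prod_{i=1}^g A_iB_iA_i^{-1}B_i^{-1}=z\Big\}/\!\!/\GL_n(\Cp),\qquad z^n=1.
\]
They all have dimension $d=(2g-2)n^2+2$. Put $\zeta=\exp(2\pi\sqrt{-1}/n)$. The \textit{twisted} character variety $\M_\zeta$ is smooth \cite{HRV}, while the \textit{untwisted} one $\M_1$ is normal \cite{Si} and singular. For the remaining values of $z$ we let $\M_z$ denote the normalization.

The point counts of Hausel and Rodriguez-Villegas \cite{HRV} show that the E series of the untwisted character stacks is the plethystic exponential of that of the twisted ones. Davison \cite{Da} set out to explain this relation, and conjectured that it comes from a PBW theorem for a cohomological Hall algebra. For graded vector spaces this is a consequence of \cite{DHS} and \cite{KK}. The outcome is that $\mathrm{H}^\bullet(\M_\zeta,\mathbb{Q})$ is, up to a shift, the cohomology of a semisimple perverse sheaf on $\M_1$, the BPS sheaf, which contains the intersection complex once.

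This is what one would see if $\M_1$ had a crepant resolution that deformed to $\M_\zeta$, as happens for quiver varieties with indivisible dimension vector \cite{CBV}. But $\M_1$ has no projective symplectic resolution unless $n=g=2$ \cite{BS}. Nor can the twist be varied continuously, since $z^n=1$. We show that the picture is nevertheless correct if the resolution and the deformation are allowed to be noncommutative.

\begin{definition}[cf.\ \cite{SV}]
A \textit{twisted noncommutative crepant resolution} of a normal affine variety $X$ is an algebra of finite global dimension with centre $\OO(X)$, which is a finitely generated maximal Cohen--Macaulay $\OO(X)$-module and is Azumaya in codimension one. An algebra is \textit{homologically smooth of dimension $d$} if it has a resolution of length $d$, and none shorter, by finitely generated projective bimodules.
\end{definition}

We say that $\epsilon\in\Cp^*$ has \textit{level} $\ell\geq 2$ if either $\ell$ is odd and $\epsilon$ has order $\ell$, or $\ell$ is even and $\epsilon$ has order $2\ell$.

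\begin{theorem}\label{main}
There are a Zariski open subset $\mathcal{U}\subset\Cp^*$ containing $1$, and a flat $\OO(\mathcal{U})$-algebra $A$, with the following properties.
\begin{enumerate}
\item The fibre $A_1$ is $\OO(\M_\zeta)$.
\item Every fibre of $A$, including the generic one, is homologically smooth of dimension $d$.
\item If $\epsilon\in\mathcal{U}$ has level $\ell$, then $A_\epsilon$ is a twisted noncommutative crepant resolution of $\M_{\zeta^\ell}$, Azumaya over the locus of irreducible representations.
\end{enumerate}
In particular, if $\epsilon$ has level a large multiple of $n$, then $A_\epsilon$ resolves the untwisted character variety $\M_1$.
\end{theorem}

As $\ell$ varies, $\zeta^\ell$ takes every possible value. So, once resolved, the character varieties of all degrees belong to a single smooth family. This is a geometric counterpart to the independence of BPS cohomology from the degree.

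The algebra $A$ is a quantum Hamiltonian reduction, in the sense of \cite{VV,Jo,BBJ}, of the moduli algebra of Alekseev, Grosse and Schomerus \cite{AGS}. The closest earlier work is that of Ganev, Jordan and Safronov \cite{GJS}, which builds on \cite{BFG,VV,BGo}. They prove that at odd roots of unity such reductions are Azumaya over the irreducible locus. Section \ref{roots} follows their method, with changes that allow $\ell$ to be even, as it must be to reach $\M_1$ for even $n$. What is new is the behaviour at generic $q$ and over the reducible representations. Noncommutative crepant resolutions of many quotients of linear spaces were built by \v{S}penko and Van den Bergh \cite{SV}, and categorical ones of some singular symplectic moduli spaces by P\u{a}durariu and Toda \cite{PT}. Those constructions use windows of weights. Ours does not, and its point is that it comes with a deformation to the twisted variety.

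The proof passes from roots of unity to generic $q$ and back. At levels prime to $n$ no reducible representations appear, and many properties of these fibres transfer to generic $q$ by generic freeness. Finite homological dimension is not one of them. We prove it in Section \ref{generic} by a noncommutative form of torus localization: the equivariant parameters act nilpotently away from certain highest weight modules, and the twist $\zeta$ forbids such modules. Comparable uses of weights appear in \cite{MN,PT}. In Section \ref{proof} we specialize the resulting bimodule resolution to all but finitely many $q$, and so to levels divisible by $n$.

\section{Moduli Algebras and Their Specializations}\label{background}

Put $G=\GL_n(\Cp)$. Let $m\colon G^{2g}\to\SL_n(\Cp)$ be the product of commutators, and let $Y_z=m^{-1}(z)$. The map $m$ is flat with irreducible fibres. Indeed, by the Frobenius formula and the character estimates of \cite{LS}, each fibre has $(1+o(1))p^{(2g-1)n^2+1}$ points over a field with $p$ elements. The open set $Y_z^{\mathrm{irr}}$ of irreducible representations is nonempty and smooth, so $Y_z$ is reduced. It is a $\PGL_n$-torsor over an open subset $\M_z^{\mathrm{irr}}\subset\M_z$. Direct sums of representations of ranks $a$ and $n-a$ have codimension $(4g-4)a(n-a)-2\geq 2$ in $\M_z$.

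\smallbreak
Put $R=\Cp[q^{\pm1}]$ and $k=\Cp(q)$. A subscript $k$ or $\epsilon$ denotes base change to $k$ or to $q=\epsilon$. To \textit{shrink} $R$ is to invert a nonzero element, and \textit{almost all} means all but finitely many. We write $q^\bullet$ for an unspecified integer power of $q$.

Let $P=\mathbb{Z}^n$ be the weight lattice, with its standard form, and let $Q$ be the root lattice. Let $U$ be Lusztig's $R$-form of $U_q(\mathfrak{gl}_n)$. Unless we say otherwise, $U$-modules are integrable of type one. The universal R-matrix $\RR$ acts on $V\otimes W$ as $q^{(\wt,\wt)}$ plus terms that raise the weight in $V$ and lower it by the same amount in $W$. Put $\RR'=\RR_{21}$.

The \textit{moduli algebra} $D$ is generated by the entries of invertible matrices $X^V_\gamma\in\End(V)\otimes D$. Here $1\leq\gamma\leq 2g$, the matrices are natural in the finite free $U$-module $V$, and each satisfies $X^{V\otimes W}=X^V_{[1]}\RR'X^W_{[2]}\RR'^{-1}$. Bracketed subscripts indicate tensor factors. We call the indices $\gamma$ \textit{loops}, and the pairs $\{2i-1,2i\}$ \textit{handles}. For $\gamma\leq\delta$ the matrices $X=X^V_\gamma$ and $Y=X^W_\delta$ satisfy
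\begin{equation}\label{exchange}
\RR\, X_{[1]}\,T\,Y_{[2]}=Y_{[2]}\,\RR\, X_{[1]}\,T',\qquad
(T,T')=\begin{cases}(\RR',\RR')&\text{same loop,}\\(\RR',\RR^{-1})&\text{same handle, }\gamma<\delta,\\(\RR^{-1},\RR^{-1})&\text{different handles.}\end{cases}
\end{equation}
An entry of (\ref{exchange}) expresses $xy-q^\bullet yx$, for entries $x$ of $X$ and $y$ of $Y$, as a sum of products of other entries. The table records how an off-diagonal term of each R-matrix changes the indices, with $\uparrow$ meaning towards higher weight.
\begin{equation}\label{table}
\begin{array}{c|ccc|ccc}
&\multicolumn{3}{c|}{\text{left side}}&\multicolumn{3}{c}{\text{right side}}\\
&\RR&T=\RR^{-1}&T=\RR'&\RR&T'=\RR^{-1}&T'=\RR'\\\hline
X&\text{row}\downarrow&\text{col}\uparrow&\text{col}\downarrow&\text{row}\downarrow&\text{col}\uparrow&\text{col}\downarrow\\
Y&\text{row}\uparrow&\text{row}\uparrow&\text{row}\downarrow&\text{col}\downarrow&\text{col}\downarrow&\text{col}\uparrow
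\end{array}
\end{equation}
On the left side the row of $Y$ is changed first by $\RR$ and then by $T$.

We use three standard facts, for which see \cite{BFR}, and also \cite{AGS,VV,Jo,BBJ}.
\begin{enumerate}
\item[(F1)] The entries of the $X^V_\gamma$, for fixed $\gamma$, span a copy $L^{(\gamma)}$ of the reflection equation algebra $L$. As an $R$-module $L$ is the quantum coordinate ring, $X^V$ being the matrix of coefficients of $V$. Multiplication identifies $\bigotimes_\gamma L^{(\gamma)}$ with $D$. The coadjoint action makes $D$ a right $U$-module algebra, the braided tensor product of its $g$ handles. The entry $X_{vw}$ has weight $\wt v-\wt w\in Q$. At $q=1$ we recover $\OO(G^{2g})$.
\item[(F2)] Evaluating the first leg of $\RR\RR'$ in $V$ defines an embedding of algebras $\Phi\colon L\to U$, and $\Delta\Phi(L)\subset\Phi(L)\otimes U$.
\item[(F3)] Let $\theta$ be the ribbon element and put $C=\prod_{i}\theta^2X_{2i-1}X_{2i}^{-1}X_{2i-1}^{-1}X_{2i}$. Then $C^{\det}=1$. The rule $X^V\mapsto\zeta^{-j}C^V$, for $V$ of degree $j$, defines an equivariant homomorphism $\mu\colon L\to D$ with
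\begin{equation}\label{moment}
x\,\mu(l)=\sum\mu(l_{(1)})\,(x\cdot l_{(2)})\qquad(x\in D,\ l\in L).
\end{equation}
\end{enumerate}
The factor $\zeta^{-j}$ is our twist; it does not affect (\ref{moment}). As $\zeta^n=1$, the map $\mu$ factors through $L'=L/(X^{\det}-1)$.

Let $\Lambda^j$ be the $j$th fundamental module, let $o$ index its lowest weight vector, and let $\nu_j$ be the weight of that vector. Then $\Phi$ sends the corner entry $X^{\Lambda^j}_{oo}$ to $K_{2\nu_j}$. For $j<n$ it sends the two adjacent entries to $(q-q^{-1})E_{n-j}$ and $(q-q^{-1})F_{n-j}$, up to invertible Cartan factors.

\smallbreak
Let $\CC$ be the category of $U$-equivariant right $D$-modules with weights in $Q$ on which each $\mu(l)$ acts as $\Phi(l)$. Let $I$ be the span of the entries of the matrices $\mu(X^V)-1$, and put
\[
M=D/ID,\qquad M'=D/DI,\qquad A=D^U/(D^U\cap ID).
\]
By (\ref{moment}), $M$ lies in $\CC$ and $D^U$ commutes with $\mu(L)$, so $A$ is an algebra acting on the left of $M$. Over $k$, applying the projection onto invariants to (\ref{moment}) and its inverse shows that $(DI)^U=(ID)^U$. So after shrinking, $A$ also acts on the right of $M'$.

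\begin{lemma}\label{pbw}
The algebras $L$, $D$, $D^{\op}$ and $D\otimes D^{\op}$ are noetherian, and a finitely generated module over any of them becomes free over $R$ after shrinking. Furthermore $\gld L_\epsilon\leq n^2$ for all $\epsilon$, and $\gld(D_k\otimes B)\leq 2gn^2+\gld B$ for every $k$-algebra $B$.
\end{lemma}
\begin{proof}
Let $D^+$ be the graded subalgebra generated by the entries $X_{\gamma,ij}$ for the vector representation. Then $D$ is obtained by inverting the $X_\gamma^{\det}$, which $q$-commute with the generators. So $D$ is also a quotient of a graded skew polynomial ring $\widetilde D=D^+[y_1,\ldots,y_{2g}]$.

Choose integers $a_1>a_2>b_1>b_2>a_3>a_4>b_3>b_4>\cdots$ and $c\gg0$. Filter $D^+$ by giving $X_{\gamma,ij}$ degree $c-a_\gamma i+b_\gamma j$. Every move in (\ref{table}) lowers the degree, except that the first and last preserve it when $\gamma=\delta$. The leading parts of (\ref{exchange}) are therefore the relations of a twist, by a bicharacter with values in $q^{\mathbb{Z}}$, of a tensor power of the quantum matrix algebra. By (F1) the ranks agree, so this twist is the associated graded algebra. It has in turn a filtration whose associated graded algebra is a polynomial ring in $2gn^2$ variables that $q$-commute \cite{BG}. The same holds for a single loop. This gives the noetherian property and the bounds on global dimension \cite[Ch.1, Ch.7]{MR}.

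For generic freeness we reduce in the same way to a cyclic module over such a polynomial ring. Fix a monomial order, and let $\mathfrak{a}_\alpha\subset R$ be the ideal of leading coefficients of relations with leading exponent $\alpha$. Then $\mathfrak{a}_\alpha\subset\mathfrak{a}_{\alpha+\beta}$. By Dickson's lemma we can shrink $R$ so that each $\mathfrak{a}_\alpha$ is $0$ or $R$, and the module is then free.
\end{proof}

\begin{lemma}\label{transfer}
Let $N^\bullet$ be a bounded complex of finitely generated equivariant modules over $D$, $D^{\op}$ or $D\otimes D^{\op}$. In the last case take invariants for $U\otimes U$. After shrinking, the terms and the cohomology of $N^\bullet$ and of $(N^\bullet)^U$ are free over $R$, and
\[
\mathrm{H}^i\big((N^\bullet)^U\big)=\mathrm{H}^i(N^\bullet)^U,\qquad \big((N^\bullet)^U\big)_\epsilon=(N^\bullet_\epsilon)^U.
\]
\end{lemma}
\begin{proof}
Submodules of free $R$-modules are free. By Lemma \ref{pbw} it is therefore enough to show that a finitely generated equivariant module $N$ has $\mathrm{H}^{>0}(U,N)=0$ after shrinking. We then apply this to all terms, cycles, boundaries and cohomology modules, and to multiplication by $q-\epsilon$.

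We treat $D$, the other cases being the same. Over $k$ the $U$-modules are semisimple and $D_k$ has finite global dimension. So $N_k$ has a finite resolution by summands of modules $V\otimes D_k$ with $V$ finite dimensional. Spread this out, using sums of dual Weyl modules as lattices in the $V$. It is exact after shrinking, by Lemma \ref{pbw}. The quantum coordinate ring has a good filtration, and tensor products preserve this property \cite[27.3, 29.3]{Lu}, \cite{Do}. So each $V\otimes D$ has no higher cohomology, and neither has $N$.
\end{proof}

Thus a cohomology module of such a complex vanishes over $k$ if and only if it vanishes at infinitely many $\epsilon$, and if and only if it vanishes at almost all $\epsilon$.

\begin{proposition}\label{family}
Over a Zariski open neighbourhood of $1$ the algebra $A$ is flat, $A=M^U$, and $A_\epsilon=(M_\epsilon)^U\neq0$. Moreover $A_1=\OO(\M_\zeta)$.
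\end{proposition}
\begin{proof}
Take a free resolution $F$ of the $L'$-module $R$ on which all $X^V$ act as the identity. Then $F\otimes_{L'}D$ is a complex of free $R$-modules with $\mathrm{H}_0=M$. Its specialization at $1$ has no higher homology, since $m$ is flat. So $M$ has no $(q-1)$-torsion, and $M_1=\OO(Y_\zeta)$. Taking invariants is exact over the local ring of $1$, which proves the assertions at $1$ and shows that $A_k\neq 0$. At almost all other points they follow from Lemma \ref{transfer}, applied to $D\to M$.
\end{proof}

\section{The Fibres at Roots of Unity}\label{roots}

Let $\epsilon$ have level $\ell$ and put $z=\zeta^\ell$. Note that $\epsilon^\ell=(-1)^{\ell-1}$ and $\epsilon^{\ell^2}=1$. The quantum Frobenius gives a monoidal functor $V\mapsto V^{[\ell]}$ from $G$-modules to $U_\epsilon$-modules, multiplying weights by $\ell$. In any $U_\epsilon$-module $N$, the vectors with weights in $\ell P$ that are killed by all $E_i$ and $F_i$ form the largest submodule in the image of this functor \cite[Ch.35]{Lu}, \cite[Ch.3]{Do}. We call it $N^u$, so that $N^U=(N^u)^G$. On $V^{[\ell]}\otimes W$ both $\RR$ and $\RR'$ act by the signs $\epsilon^{(\wt,\wt)}$.

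It follows that the entries of the $X_\gamma^{V^{[\ell]}}$ generate a subalgebra $Z\cong\OO(G^{2g})$ of $D_\epsilon$. By (\ref{exchange}), an element of $Z$ of weight $\ell\alpha$ commutes with an element of weight $\beta$ up to the sign $\epsilon^{\ell(\alpha,\beta)}$. To remove the sign when $\ell$ is even, choose an integral bilinear form $b$ on $Q$ with $b(\alpha,\beta)+b(\beta,\alpha)=(\alpha,\beta)$. Put $b=0$ if $\ell$ is odd. In this section we rescale products of homogeneous elements, in algebras and modules, by $q^{b(\wt,\wt)}$. This makes $Z$ central. It changes neither graded submodules, nor products at $\epsilon$ of elements with weights in $\ell Q$, and so it does not change $A_\epsilon$.

The PBW basis of the quantum coordinate ring shows that $L_\epsilon$ is free of rank $\ell^{n^2}$ over $\OO(G)$, and $D_\epsilon$ is free of rank $\ell^{2gn^2}$ over $Z$. Since $(X^{\det})^\ell=\det$, the algebra $L'_\epsilon$ is finite and projective over $\OO(\SL_n)$. The restriction of $\mu$ to $\OO(\SL_n)$ is pullback along $z^{-1}m$.

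\begin{proposition}\label{azumaya}
The algebra $D_\epsilon$ is Azumaya over $Z$ in a neighbourhood of $Y_z$.
\end{proposition}
\begin{proof}
We first show that the fibre at the trivial representation is a matrix algebra. Its ideal $\mathfrak{m}\subset Z$ is graded, and rescaling by a bicharacter preserves graded matrix algebras. So in this step we may use the original product.

Let $H$ be the fibre for a single handle, with matrices $X$ and $Y$. It has dimension $\ell^{2n^2}$, and acts on $H/(Y-1)H\cong\overline L:=L_\epsilon/\mathfrak{m}L_\epsilon$. Applying (\ref{exchange}) to the class of $1$ gives
\[
1\cdot X_{[1]}\RR'Y_{[2]}=1\cdot X_{[1]}\RR^{-1}.
\]
Solving this triangular system, we see that an entry $y$ of $Y$ acts by $X^V\mapsto X^V\varphi(y)$, for an element $\varphi(y)\in U_\epsilon$ independent of $V$. For the corner entry of $Y^{\Lambda^j}$ we get $K_{-2\nu_j}$. For its two neighbours we get $E_{n-j}$ and $F_{n-j}$, up to invertible Cartan factors. By the PBW theorem the algebra formed by the $\varphi(y)$ has dimension at least $\ell^{n^2}$.

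For $l\in\overline L$, the element $yl$ acts by $x\mapsto\sum x_{(1)}\langle\varphi(y),x_{(2)}\rangle\,l$, where we use the matrix coproduct. This is the convolution of the projection $L_\epsilon\to\overline L$ with the map $\langle\varphi(y),-\rangle\,l$. The projection is invertible under convolution, because the matrices $X^V$ are invertible. So the image of $H$ in $\End(\overline L)$ has dimension at least $\ell^{2n^2}$, and $H$ is the full endomorphism algebra. Now $\overline L$ is a graded module for the small quantum group, compatibly with the action of $H$. The braided tensor product of $g$ copies of $H$ is therefore the endomorphism algebra of $\overline L^{\otimes g}$.

\smallbreak
Next put $q=\epsilon e^h$. If $\tilde f\in D$ lifts $f\in Z$, then $[\tilde f,-]/h$ induces a derivation of $D_\epsilon$. We compute these derivations on $Z$. Let $W$ be the $\ell$th quantum symmetric power of the vector representation $V$. Its extremal weight vectors span $V^{[\ell]}\subset W_\epsilon$, and its other weights are not in $\ell P$. The extremal block of $X_\gamma^W$ lifts generators of $Z$. After multiplying the other basis vectors by $\sqrt h$, every matrix coefficient between the extremal block and its complement is divisible by $\sqrt h$.

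Consider an entry of (\ref{exchange}) for $W\otimes W$ with four extremal indices. R-matrices preserve total weight, and each tensor factor meets only one of $X$ and $Y$. So a term in which one tensor factor leaves the extremal block and returns is a term in which both do, and it is divisible by $h^2$. Hence modulo $h^2$ the extremal blocks satisfy (\ref{exchange}), with $\RR$ replaced by its extremal block. That block has diagonal entries $q^{\ell^2\delta_{ij}}$. By the formula for $\mathfrak{gl}_2$, its nonzero off-diagonal entries equal
\[
q^{-\ell}\prod_{r=1}^{\ell}(q^{2r}-1)\equiv 2\ell^2h \pmod{h^2}.
\]
So to first order it is the R-matrix of $V$ at $q=e^{\ell^2h}$. The induced bracket on $Z$ is thus $\ell^2$ times the semiclassical limit of (\ref{exchange}), which is the Fock--Rosly bracket. Rescaling by $b$ only adds $Z$-multiples of grading derivations.

We conclude that every Hamiltonian vector field of the Fock--Rosly structure lifts to a derivation of $D_\epsilon$. The fibres of $D_\epsilon$ are therefore isomorphic along each symplectic leaf \cite{BGo}. By \cite[Sec.2]{GJS} the preimage under $m$ of the big Bruhat cell is an open leaf. It contains $Y_z$ and the trivial representation.
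\end{proof}

\begin{proposition}\label{flat}
The algebra $D_\epsilon$ is flat over $L'_\epsilon$, and $M_\epsilon$ is locally free over $Y_z^{\mathrm{irr}}$.
\end{proposition}
\begin{proof}
The proof of Lemma \ref{pbw} applies to the rescaled product. Adjoining an $n$th root $t$ of the homogeneous central unit $X^{\det}$ to $L_\epsilon$ gives $L'_\epsilon[t^{\pm1}]$, so $L'_\epsilon$ has finite global dimension. Let $\overline L'$ be its fibre at a point of $\SL_n$, and let $\overline D$ be the corresponding quotient of $D_\epsilon$. The finite dimensional algebra $\overline L'$ is locally the quotient of $L_\epsilon$ by a central regular sequence of length $n^2$. It is therefore self-injective, and its modules of finite flat dimension are flat.

As $m$ is flat, $\Tor^{L'_\epsilon}_i(N,D_\epsilon)=\Tor_i^{\overline L'}(N,\overline D)$ for every $\overline L'$-module $N$. This vanishes for $i>\gld L'_\epsilon$, so $\overline D$ is flat and it vanishes for all $i>0$. For an arbitrary finitely generated $L'_\epsilon$-module the Tor modules are finitely generated over $Z$. The local criterion for flatness now gives the first claim.

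Take the point of $\SL_n$ for which $\overline D=D_\epsilon|_{Y_z}$, so that $M_\epsilon=\Cp\otimes_{\overline L'}\overline D$. If $\rho$ is a smooth point of $Y_z$, a Koszul resolution shows that the fibre $D_\rho$ has finite flat dimension over $\overline L'$. So it is flat. The derived fibre of $M_\epsilon$ at $\rho$ is $\Cp\otimes^{\mathbf L}_{\overline L'}D_\rho$, which thus lies in degree zero.
\end{proof}

\begin{proposition}\label{descent}
The algebra $(M_\epsilon)^U$ is a finite algebra over $\OO(Y_z)^G$. Its restriction to $\M_z^{\mathrm{irr}}$ is either zero or Azumaya. If $\ell$ is prime to $n$ and $M_\epsilon\neq0$, then it is Azumaya over the smooth variety $\M_z$, and every nonzero finitely generated $N\in\CC_\epsilon$ has $N^U\neq0$.
\end{proposition}
\begin{proof}
Let $N\in\CC_\epsilon$ be finitely generated. Since $\Phi(X^{V^{[\ell]}})=1$, it is a coherent sheaf on $Y_z$. The entries of $\Phi(X^{\Lambda^j})$ listed above show that the vectors killed by $I$ are exactly those in $N^u$. So $N^u=\Hom_{D_\epsilon}(M_\epsilon,N)$. This is a $G$-equivariant coherent sheaf on $Y_z$, and the centre of $G$ acts trivially because the weights lie in $Q$. Taking $N=M_\epsilon$ gives the first claim.

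On the connected variety $Y_z^{\mathrm{irr}}$, the module $M_\epsilon$ is either zero or a projective generator for the Azumaya algebra $D_\epsilon$, by Propositions \ref{azumaya} and \ref{flat}. In the second case $M_\epsilon^u$ is Azumaya there, and $N^u$ is nonzero wherever $N$ is. Now descend along the torsor $Y_z^{\mathrm{irr}}\to\M_z^{\mathrm{irr}}$. If $\ell$ is prime to $n$ then $Y_z^{\mathrm{irr}}=Y_z$.
\end{proof}

We call $\epsilon$ \textit{coprime} if its level is odd and prime to $n$.

\begin{corollary}\label{morita}
The algebra $D_k$ is flat over $L'_k$. The functor $N\mapsto N^U$ is an equivalence from $\CC_k$ to the category of right $A_k$-modules, with inverse $-\otimes_{A_k}M_k$.
\end{corollary}
\begin{proof}
Take an exact sequence $F_2\to F_1\to F_0$ of finitely generated free $L'_k$-modules and spread it out. By Lemma \ref{pbw} it is exact at almost all $\epsilon$. By Proposition \ref{flat} it remains exact after tensoring with $D_\epsilon$ for almost all coprime $\epsilon$. By Lemma \ref{pbw} again it remains exact after tensoring with $D_k$. This proves flatness.

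On $\CC_k$ the finitely generated object $M_k$ represents the exact functor $N\mapsto N^U$. It remains to show that it is a generator. Suppose that $N$ is finitely generated and $N^U=0$, and choose a lattice in $N$. By Lemma \ref{transfer} and Proposition \ref{descent}, $N_\epsilon=0$ for almost all coprime $\epsilon$. So $N=0$.
\end{proof}

\section{Torus Localization at Generic $q$}\label{generic}

In this section we work over $k$, with the original product, and omit the subscript $k$. We first bound homological dimension for the reduction of $D$ by the maximal torus, and then pass to $U$.

\smallbreak
By \cite{JL}, $U$ is obtained from $\Phi(L)$ by inverting the $K_{2\nu_j}$ and adjoining their square roots $K_{\nu_j}$. By (\ref{moment}) the corresponding elements of $D$ $q$-commute with all homogeneous elements, so we may do the same to $D$. The element $K_{\nu_n}$ is then central with square $1$, and we set it equal to $1$. We obtain algebras
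\[
U^\circ=U/(K_{\nu_n}-1),\qquad D^\circ=U^\circ\otimes_{L'}D.
\]
Equivalently, $D^\circ$ is the quotient of the smash product $U\ltimes D$ by the relations $\Phi(l)=\mu(l)$ and $K_{\nu_n}=1$. By Corollary \ref{morita} it is flat over $U^\circ$.

Fix a $k$-algebra $B$ of finite global dimension. Let $\GG$ be the category of $Q$-graded right $D^\circ\otimes B$-modules. It has finite global dimension by Lemma \ref{pbw}, since $D^\circ$ is a crossed product of a localization of $D$ by a finite group. For $\nu\in P$ let $z_\nu$ act in degree $\lambda$ as $q^{-(\nu,\lambda)}K_\nu$. These natural automorphisms make $\GG$ linear over the Laurent polynomial ring in $z_{\nu_1},\ldots,z_{\nu_{n-1}}$, and projective objects are flat over this ring. Let $\WW\subset\GG$ be the subcategory on which all $z_\nu=1$. Its objects are the \textit{weight modules}, and they need not be integrable.

Since $\WW$ is cut out of $\GG$ by a central regular sequence, it carries cohomology operators \cite{Ei}. For $\alpha\in Q$ let $u_\alpha$ be the Hochschild class, of degree two, of the first order deformation $z_\nu=1+t(\nu,\alpha)$. These classes give a central action of $S=\Sym(Q\otimes k)$ on $\mathrm{D}^b(\WW)$. We use two properties.
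\begin{enumerate}
\item[(O1)] The class $u_\alpha\in\Ext^2_\WW(N,N)$ is the obstruction to lifting $N$ to this deformation.
\item[(O2)] If each $u_\alpha$ is nilpotent on each object of $\mathrm{D}^b(\WW)$, then every $N\in\WW$ has finite injective dimension.
\end{enumerate}
For (O2), let $i_*\colon\WW\to\GG$ be the inclusion and $i^!$ its derived right adjoint. Then $i^!i_*N$ has finite injective dimension. Up to a shift it is the iterated cone, on $N$, of a basis of the operators $u_\alpha$. An object on which $u^r$ vanishes is a shifted summand of the cone of $u^r$, which is an iterated extension of shifted cones of $u$. So $N$ lies in the thick subcategory generated by $i^!i_*N$.

\smallbreak
Fix $0<j<n$. The weight vectors of $\Lambda^j$ are indexed by $j$-element subsets $v\subset\{1,\ldots,n\}$, which we partially order by weight. Let $x_{\gamma,v}=(X_\gamma^{\Lambda^j})_{ov}$ be the entries of the last row. The row index $o$ cannot move down, so (\ref{table}) gives the following relations, in which sums have unspecified coefficients. On one loop,
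\begin{equation}\label{rel1}
x_{\gamma,v}x_{\gamma,w}=q^\bullet x_{\gamma,w}x_{\gamma,v}+\sum_{w'>w}x_{\gamma,w'}x_{\gamma,v'},\qquad \wt v'+\wt w'=\wt v+\wt w.
\end{equation}
For $\gamma<\delta$,
\begin{equation}\label{rel2}
x_{\gamma,v}\,y=q^\bullet y\,x_{\gamma,v}+\sum_{v'>v}(x_{\gamma,v'}\,y'+y''x_{\gamma,v'}).
\end{equation}
Here $y,y',y''$ are last row entries of $X_\delta^{\Lambda^j}$ if $\gamma$ and $\delta$ form a handle, and are arbitrary entries of $X_\delta^{\Lambda^j}$ otherwise.

For $x\in D^\circ$, write $\lambda_x$ and $\rho_x$ for left and right multiplication. An element is \textit{$x$-finite} if it is killed by a product of operators $\lambda_x-q^\bullet\rho_x$.

\begin{lemma}\label{finite}
If $x=x_{\gamma,v}$ then every element of $D^\circ$ is $x$-finite.
\end{lemma}
\begin{proof}
The $x$-finite elements form a subalgebra. Indeed, if $p(\lambda_x,\rho_x)$ kills $e$ and $p'(\lambda_x,\rho_x)$ kills $e'$, then $ee'$ is killed by the resultant in $s$ of $p(\lambda_x,s)$ and $p'(s,\rho_x)$. Also, $e$ is $x$-finite as soon as some $xe-q^\bullet ex$ is. The $K_\nu$ are $x$-finite, so it suffices to treat matrix entries $e$. We do this in three steps.

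First let $e=x_{\gamma,w}$ with $w\neq v$. Apply (\ref{rel1}), exchanging the roles of $v$ and $w$ if $v>w$. Neither $v$ nor $w$ then occurs in the sum. The subsets that do occur lie between $v\cap w$ and $v\cup w$, so they meet $v$ in more elements than $w$ does. We conclude by induction on $|w\setminus v|$.

Next let $e$ be any entry on the loop $\gamma$, and use (\ref{exchange}) with $x$ in the matrix $X$. Both factors $\RR$ contribute only diagonal terms. By (\ref{table}), $xe-q^\bullet ex$ is a sum of products of an entry $x_{\gamma,v'}$ with an entry obtained from $e$ by moving its row down or its column up. By induction all of $L^{(\gamma)}$ is $x$-finite.

Finally let $e$ lie on another loop. Then $xe-q^\bullet ex$ is a sum of products of an element of $L^{(\gamma)}$ with an entry obtained by moving the indices of $e$. If the loop of $e$ comes after $\gamma$, both factors $\RR$ are again diagonal, and each index of $e$ moves in only one direction. If it comes before $\gamma$, the row of $e$ moves down and the column moves up, with one exception: within a handle, $T=\RR'$ moves the column down. That move also lowers the row of $x$, so it occurs only after $\RR$ has raised that row and lowered the row of $e$. In all cases induction on the row, and then on the column, applies.
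\end{proof}

In particular the powers of $x$ form an Ore set in $D^\circ$. Put $e_j=\prod_{v\neq o}u_{\nu_j-\wt v}\in S$.

\begin{proposition}\label{localization}
The element $e_j$ is nilpotent on every object of $\mathrm{D}^b(\WW)$.
\end{proposition}
\begin{proof}
The objects on which $e_j$ is nilpotent form a thick subcategory, so it is enough to treat modules.

\textit{Step 1.} Suppose that $x=x_{\gamma,v}$, of weight $\alpha=\nu_j-\wt v$, acts invertibly on $N\in\WW$. Consider the algebra spanned by the homogeneous $B$-linear operators on $N$ on which conjugation by $x$ is locally finite with eigenvalues in $q^{\mathbb{Z}}$. By Lemma \ref{finite} it contains the image of $D^\circ$. Multiplying the generalized $q^a$-eigenspace by $a$ defines a derivation $\partial$, and for the right choice of sign $\partial K_\nu=(\nu,\alpha)K_\nu$. Letting $y\in D^\circ$ act on $N[t]/t^2$ as $y+t\,\partial y$ gives a lift as in (O1). So $u_\alpha$ vanishes on $N$.

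\textit{Step 2.} List the $x_{\gamma,v}$ with $v\neq o$ as $x_1,\ldots,x_s$, by increasing $\gamma$ and, within a loop, with higher $v$ first. Let $W_i$ be the span of those $x_h$ with $h\leq i$ that lie on the same loop $\gamma$ as $x_i$. For each $\delta\geq\gamma$, relations (\ref{rel1}) and (\ref{rel2}) provide a subalgebra $H$ containing all $x_{\delta,w}$ such that
\begin{equation}\label{normal}
HW_i\subset W_iH.
\end{equation}
Call $N$ \textit{$W$-torsion} if each $f\in N$ has $fW^r=0$ for large $r$. Let $\WW_i$ consist of the weight modules that are $W_h$-torsion for all $h\leq i$.

Let $N\in\WW_{i-1}$ and $x=x_i$. We claim that $N[x^{-1}]\in\WW_{i-1}$. Let $W=W_h$ with $h<i$, and suppose $fW^r=0$. Given $w\in W^r$ and $a\geq0$, Lemma \ref{finite} gives $wx^{c}=x^aw'$ for some $c$ and some $w'\in k[x]\,w\,k[x]\subset W^rH$. Then $fx^{-a}w=fw'x^{-c}=0$, proving the claim.

So the kernel and cokernel of $N\to N[x^{-1}]$ lie in $\WW_{i-1}$, and $x$ is locally nilpotent on them. They are also $W_i$-torsion. To see this write $W_i=W+kx$, where $W$ is $W_{i-1}$ or $0$, and let $fW^r=0$. By (\ref{normal}), a word with at least $r$ letters from $W$ kills $f$. So does any long enough word with fewer, since $x$ is locally nilpotent and $W$ is finite dimensional.

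Thus $N$ is built from two objects of $\WW_i$ and from $N[x^{-1}]$, on which $e_j$ vanishes by Step 1. It remains to show that $\WW_s=0$.

\textit{Step 3.} Let $J_\gamma$ be the span of the $x_{\gamma,v}$ with $v\neq o$, and put $a_\gamma=x_{\gamma,o}$. Suppose $0\neq N\in\WW_s$, and let $N^J$ be the graded subspace killed by all $J_\gamma$. By (\ref{normal}), the kernel of $J_\gamma$ is stable under $x_{\delta,w}$ for $\delta\geq\gamma$. Multiplying a nonzero vector by maximal powers of $J_1,J_2,\ldots$ in turn shows that $N^J\neq0$. For $\gamma<\delta$, (\ref{rel2}) and (\ref{normal}) give
\[
a_\gamma x_{\delta,w}\equiv q^\bullet x_{\delta,w}a_\gamma\pmod{J_\gamma D}.
\]
So the $a_\gamma$ preserve $N^J$ and $q$-commute on it.

Write $X_\gamma$ for $X_\gamma^{\Lambda^j}$. For $f\in N^J$ we have
\[
f\,(X_\gamma)_{ow}=\delta_{ow}\,fa_\gamma,\qquad\text{and hence}\qquad fa_\gamma\,(X_\gamma^{-1})_{ow}=\delta_{ow}\,f.
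\]
In particular $a_\gamma$ is injective on $N^J$. Take a homogeneous $0\neq f_0\in N^J$ and put $f=f_0a_1\cdots a_{2g}$. The matrix $C^{\Lambda^j}$ is a power of $q$ times a product of commutators. Applying its factors one at a time, we find $fC_{oo}=q^\bullet f$. On the other hand $C_{oo}=\zeta^jK_{2\nu_j}$ in $D^\circ$, so $fC_{oo}=\zeta^jq^\bullet f$. As $q$ is transcendental, $\zeta^j=1$. This contradicts $0<j<n$.
\end{proof}

\begin{proposition}\label{weight}
Every object of $\WW$ has finite injective dimension.
\end{proposition}
\begin{proof}
We first construct Weyl group symmetries. Let $\mathbb{T}$ be Lusztig's operator on integrable modules for the $i$th simple reflection. On a tensor product it is $\mathbb{T}\otimes\mathbb{T}$ composed with an invertible series $\sum c_r\,h_r\otimes h'_r$, where $\{h_r,h'_r\}=\{E_i^r,F_i^r\}$ \cite[5.3.4]{Lu}. Let $N$ be an integrable $U\ltimes D$-module. The action map $N\otimes D\to N$ is $U$-linear, so for $y\in D$ we have
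\[
\mathbb{T}^{-1}y\,\mathbb{T}=\sum_r c_r\,h_r\,\big((y\mathbb{T})\cdot h'_r\big)
\]
as operators on $N$. The sum is finite, and is an element of $U\ltimes D$ independent of $N$. The same holds for $\mathbb{T}^{-1}$. As $U\ltimes D$ acts faithfully on the sum of the modules $V\otimes D$, conjugation by $\mathbb{T}$ defines an automorphism of $U\ltimes D$. It likewise defines one of $U\ltimes L$, compatible with $\mu$. The ideal of $U\ltimes L$ generated by the $l-\Phi(l)$ is the common annihilator of the finite dimensional $U$-modules, so it is preserved. We obtain an automorphism of $D^\circ$ acting on the $K_\nu$ and on the grading by the reflection.

It follows that Proposition \ref{localization} holds for every Weyl conjugate of $e_j$, that is, for $\prod_{w\neq v}u_{\wt v-\wt w}$ with $v$ any $j$-element subset. A geometric point of $\operatorname{Spec} S$ other than the origin is represented by $(y_1,\ldots,y_n)$ with the $y_i$ not all equal. Choose a $\mathbb{Q}$-linear map $\phi\colon\overline{k}\to\mathbb{Q}$ with the $\phi(y_i)$ not all equal, and let $v$ be the set of indices where $\phi(y_i)$ is least. Then $\sum_{i\in v}y_i\neq\sum_{i\in w}y_i$ for every other $w$ of the same size. So the conjugates of $e_1,\ldots,e_{n-1}$ vanish simultaneously only at the origin. By the Nullstellensatz each $u_\alpha$ is nilpotent on each object, and (O2) applies.
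\end{proof}

\begin{lemma}\label{borel}
In the category of weight $U^\circ$-modules, $E=\Ext^\bullet(k,k)$ is generated by $1$ as an $S$-module. For integrable $N$ we have $\Ext^\bullet(k,N)=N^U\otimes E$.
\end{lemma}
\begin{proof}
Let $R_{(1)}$ be the local ring of $R$ at $1$. The $R_{(1)}$-form of $U^\circ$ generated by the $E_i$, $F_i$, $K_\nu$ and $(K_\nu-1)/(q-1)$ is noetherian, and specializes to $U(\mathfrak{sl}_n)$. Resolve its trivial module by finitely generated projective weight modules. Applying $\Hom(-,R_{(1)})$ gives a complex of finite free $R_{(1)}$-modules. The regular sequence $(z_{\nu_j}-1)/(q-1)$ defines operators on its cohomology, which over $k$ span the $u_\alpha$.

At $q=1$ the cohomology is $\mathrm{H}^\bullet(\mathfrak{sl}_n,\mathfrak{t})$, the cohomology of the flag variety, and the operators are the Chern classes of line bundles. It is even, and by Borel's theorem it is generated by these classes. So the cohomology over $R_{(1)}$ is free and commutes with specialization, and Nakayama's lemma gives the first claim. For the second, $N$ is a direct sum of simple modules, and the nontrivial ones have nontrivial central character.
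\end{proof}

\begin{theorem}\label{smooth}
The $k$-algebra $A$ is noetherian of finite global dimension, and has a finite resolution by finitely generated projective bimodules.
\end{theorem}
\begin{proof}
Let $F$ and $F'$ be right $A\otimes B$-modules, and put $N=F'\otimes_AM\in\WW$. Induction from weight $U^\circ$-modules to $\WW$ is exact and sends $k$ to $M\otimes B$. Restriction commutes with the operators $u_\alpha$. By Lemma \ref{borel} and Corollary \ref{morita},
\[
\Ext^\bullet_\WW(M\otimes B,N)=F'\otimes E
\]
as $S$-modules. Choose homogeneous $f_i\in S$ lifting a basis of $E$. They give morphisms
\[
F'[-\deg f_i]\to\RHom_\WW(M\otimes B,N)[-\deg f_i]\xrightarrow{f_i}\RHom_\WW(M\otimes B,N)
\]
in the derived category of $A\otimes B$-modules, and the sum of these is an isomorphism. So $F'$ is a summand of the target. By Corollary \ref{morita}, $M$ is flat over $A$. By adjunction $\Ext^i_{A\otimes B}(F,F')$ is then a summand of $\Ext^i_\WW(F\otimes_AM,N)$. Proposition \ref{weight} now shows that every $F'$ has finite injective dimension. Considering direct sums, we see that $A\otimes B$ has finite global dimension.

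The algebras $D^U$ and $D^U\otimes(D^U)^{\op}$ are bimodule summands of the noetherian algebras $D$ and $D\otimes D^{\op}$. So they are noetherian on both sides, and so are their quotients $A$ and $A\otimes A^{\op}$. Take first $B=k$ and then $B=A^{\op}$.
\end{proof}

\section{From the Twisted to the Untwisted Character Variety}\label{proof}

We now prove Theorem \ref{main}. We return to working over $R$, which we shrink finitely many times. The set $\mathcal{U}$ is the resulting open set together with the point $1$, where Proposition \ref{family} gives everything we need. Put $A^e=A\otimes A^{\op}$.

After shrinking, $A^e=(M\otimes M')^{U\otimes U}$. So every bounded complex of finitely generated projective $A^e$-modules is the complex of invariants of its tensor product with $M\otimes M'$. By Lemma \ref{transfer} its cohomology is free after shrinking, and so commutes with specialization. The same holds for complexes of right or left $A$-modules, using $M$ or $M'$.

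\begin{proposition}\label{resolution}
After shrinking, $A$ has a finite resolution $\mathcal{P}$ by finitely generated projective $A^e$-modules. The complex $\Hom_{A^e}(\mathcal{P},A^e)$ has a single cohomology module $\omega$, which lies in degree $d$ and is free over $R$.
\end{proposition}
\begin{proof}
Spread out a resolution from Theorem \ref{smooth}, beginning with the multiplication map $A^e\to A$. After shrinking its homology is free. So the higher homology vanishes, and the surjection $\mathrm{H}_0(\mathcal{P})\to A$ is an isomorphism, since it is one over $k$. In particular $\mathcal{P}_\epsilon$ resolves $A_\epsilon$.

The cohomology of the dual complex is also free after shrinking, so we can locate it at a coprime $\epsilon$. There $A_\epsilon$ is Azumaya over a smooth variety of dimension $d$, by Proposition \ref{descent}. Hence $\Ext^i_{A^e_\epsilon}(A_\epsilon,A^e_\epsilon)$ vanishes for $i\neq d$, and is an invertible bimodule for $i=d$.
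\end{proof}

This proves part (2) of Theorem \ref{main}. Crepancy will come from the following.

\begin{proposition}\label{omega}
For almost all $\epsilon$, the bimodule $\omega_\epsilon$ is projective over $A_\epsilon$ on each side.
\end{proposition}
\begin{proof}
By symmetry we consider the first factor of $A^e$. We have $\omega=\Omega^{U\otimes U}$ for a finitely generated equivariant $D\otimes D^{\op}$-module $\Omega$. Fix a finitely generated $U\otimes U$-stable $R$-submodule that generates $\Omega$. Apply to it the words of length at most $r$ in the generators of $\widetilde D^{\op}$, and let $\Omega_r$ be the $D$-submodule that the result generates. Each $\Omega_r$ is finitely generated over $D$, and $\bigoplus_r\Omega_{r}/\Omega_{r-1}$ is finitely generated over $\widetilde D\otimes\widetilde D^{\op}$. By the proof of Lemma \ref{pbw}, we may shrink so that all $\Omega_{r}/\Omega_{r-1}$ are free at once. Then each $\Omega/\Omega_r$ is free, and so is its submodule $\omega/\omega_r$, where $\omega_r=\Omega_r^{U\otimes U}$.

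Fix a coprime $\epsilon$. The invertible bimodule $\omega_\epsilon$ is finitely generated on each side, so $(\omega/\omega_r)_\epsilon=0$ for some $r$. By freeness $\omega=\omega_r$. Thus $\omega=N^U$ for the finitely generated object $N=\Omega_r^{1\otimes U}$ of $\CC$.

By Corollary \ref{morita} and Theorem \ref{smooth}, $\omega_k$ has a finite resolution $\mathcal{Q}$ by finitely generated projective $A_k$-modules. Spread it out and apply Lemma \ref{transfer} to $\mathcal{Q}\otimes_AM\to N$. We find that $\mathcal{Q}_\epsilon$ resolves $\omega_\epsilon$ for almost all $\epsilon$. The higher cohomology of $\Hom_A(\mathcal{Q},A)$ vanishes at almost all coprime $\epsilon$, and hence at almost all $\epsilon$. A finitely generated module of finite projective dimension with $\Ext^{>0}(-,A_\epsilon)=0$ is projective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Let $\epsilon\in\mathcal{U}$ have level $\ell$ and put $z=\zeta^\ell$. By Propositions \ref{family} and \ref{descent}, $A_\epsilon$ is a nonzero finite algebra over the $d$-dimensional domain $\OO(Y_z)^G$. It has finite global dimension by part (2). For a finite dimensional $A_\epsilon$-module $F$, Proposition \ref{resolution} gives
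\[
\RHom_{A_\epsilon}(F,A_\epsilon)=\RHom_{A^e_\epsilon}(A_\epsilon,F^*\otimes A_\epsilon)=\omega_\epsilon\otimes^{\mathbf L}_{A_\epsilon}F^*[-d].
\]
By Proposition \ref{omega} this lies in degree $d$. So for every maximal ideal $\mathfrak{m}$ of $\OO(Y_z)^G$, the local cohomology
\[
\mathrm{H}^i_{\mathfrak{m}}(A_\epsilon)=\varinjlim_r\Ext^i_{A_\epsilon}(A_\epsilon/\mathfrak{m}^rA_\epsilon,A_\epsilon)
\]
vanishes for $i\neq d$. Thus $A_\epsilon$ is maximal Cohen--Macaulay.

In particular its restriction to $\M_z^{\mathrm{irr}}$ is nonzero, and so is Azumaya by Proposition \ref{descent}. The complement of $\M_z^{\mathrm{irr}}$ has codimension at least two, so $A_\epsilon$ is the algebra of sections of this restriction. Its centre is therefore $\OO(\M_z^{\mathrm{irr}})=\OO(\M_z)$.
\end{proof}

\section{Conclusion and Further Directions}

The twist plays two roles above. At generic $q$ it removes the analogues of reducible representations, because $\zeta^j\notin q^{\mathbb{Z}}$ for $0<j<n$. At a root of unity the centre sees only $\zeta^\ell$, and the reducible representations return. A finite bimodule resolution can fail at only finitely many values of $q$, so for large $\ell$ the algebra stays smooth while its centre becomes singular. Our argument gives no bound on the exceptional set $\Cp^*\setminus\mathcal{U}$, and it would be useful to determine it.

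We have not proved the isomorphism of mixed Hodge structures in \cite[Conj.1.1]{Da}. Theorem \ref{main} suggests two further statements, both open here, that would tie it to that conjecture. First, for $n\mid\ell$ we expect the derived category of $A_\epsilon$ to be a Brauer twist of a reduced quasi-BPS category, in the sense of \cite{PT}, of the untwisted character stack. Its periodic cyclic homology should then be BPS cohomology. Second, we expect the periodic cyclic homology of the fibres of $A$ to form a local system on $\mathcal{U}$. This is not automatic, as the fibres are not proper. Together these would realize the isomorphism between the BPS cohomology of $\M_1$ and $\mathrm{H}^\bullet(\M_\zeta,\Cp)$, with its grading by parity, as parallel transport from a root of unity to $q=1$.

\end{document}
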